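# The log log law for singularities of locally convex plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the curvature asymptotics at the singular time for every locally convex closed immersed curve under curve shortening flow. Either the curve shrinks to a point at the Type I rate, or

$$\kappa_{\max}(t)\sim\sqrt{\frac{\log\log\frac1{T-t}}{T-t}} .$$

Angenent and Velázquez found this rate in 1995 for a class of symmetric curves. We assume no symmetry and no restriction on the number or arrangement of collapsing loops. We prove the same law for Gage's area-preserving flow when the length does not vanish, and for anisotropic flows, where the constant is given by a max–min formula. The blow-up directions are unique, and convergence to the translating profiles holds without passing to a subsequence. Finally, no closed immersed plane curve, convex or not, has a slower Type II singularity under curve shortening flow.

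## 1. Introduction

Let $\mathbb S=\mathbb R/2m\pi\mathbb Z$, and let $\varphi$ be a smooth positive function on $\mathbb S$. A closed immersed plane curve of rotation index $m$ is *locally convex* if its curvature $\kappa$ is positive. It is then parametrized by its tangent angle $\theta\in\mathbb S$.

We consider smooth families $X(\theta,t)$, $0\le t<T<\infty$, of such curves, with unbounded curvature, moving with inward normal velocity

$$v-\lambda(t),\qquad v=\varphi(\theta)\kappa .\tag{1.1}$$

We assume that, for some constant $\Lambda$,

$$|\lambda|\le\Lambda,\qquad \frac{d\lambda}{dt}\le\Lambda\Big(1+\max_{\mathbb S}v(\cdot,t)\Big).\tag{H}$$

The length $L(t)$ then has a limit $L_T$ as $t\to T$. The singularity is of *Type I* if $(T-t)\kappa_{\max}^2$ is bounded, and of *Type II* otherwise.

Curve shortening flow is the case $\varphi=1$, $\lambda=0$. Gage's area-preserving flow [Ga] and its anisotropic version have $\lambda=L^{-1}\int_{\mathbb S}\varphi\,d\theta$. By (2.2) below, they satisfy (H) whenever $\inf L>0$. This is automatic if the signed area $A$ is nonzero, since $L^2\ge4\pi|A|$.

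### Previous results

For locally convex curve shortening flow, Angenent [An2] proved that Type I singularities are asymptotic to the homothetic solutions of Abresch and Langer [AL], and that Type II singularities approach a Grim Reaper along a sequence of times. His general upper bound is $\kappa_{\max}=o((T-t)^{-1})$, which he improved to $O((T-t)^{-1/2-\epsilon})$ under an additional hypothesis on the blow-up set. Altschuler [Al] obtained subsequential Grim Reaper limits without convexity.

Angenent and Velázquez [AV] proved the exact log log rate for a class of symmetric cardioid-like curves. To my knowledge, the exact rate has not been established without symmetry.

Lin, Poon and Tsai [LPT] extended parts of [An2] to the speeds $\kappa^\alpha$, $0<\alpha\le1$, and singled out the Type II rate as the least understood question. For area-preserving flows, Anada, Ishiwata and Ushijima [AIU] proved Type II blow-up in a highly symmetric class.

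Ye and Wang [YW] removed the symmetry and allowed anisotropy, for $0<\alpha\le1$. They showed that every finite-time singularity with $\inf L>0$ is of Type II and has a translating profile along a selected sequence of times. They do not determine the rate, and they leave uniqueness of the blow-up direction open.

### New results

Write $\mathbf t=(\cos\theta,\sin\theta)$ and $\mathbf n=(-\sin\theta,\cos\theta)$, and put

$$\mathcal R(t)=\sqrt{\frac{\log\log\frac1{T-t}}{T-t}} .$$

**Theorem 1.** *Let $X$ be a locally convex solution of (1.1) satisfying (H), with unbounded curvature as $t\to T<\infty$.*

*(a) If $L_T=0$, the singularity is of Type I.*

*(b) If $L_T>0$, the set of angles near which $\kappa$ is unbounded is a nonempty finite union of disjoint closed intervals. Each has the form $I=[\theta_0,\theta_0+n\pi]$ with $n\ge1$ an integer, and $X(I,t)$ shrinks to a point $x_I$. For each such interval put*

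$$D_j=\varphi(\theta_0+j\pi),\qquad d_i=\max\Big\{\min_{0\le j<i}D_j,\ \min_{i\le j\le n}D_j\Big\}\quad(1\le i\le n).\tag{1.2}$$

*Define $\mathcal V(\theta)=\sqrt{d_i}\,|\sin(\theta-\theta_0)|$ on $[\theta_0+(i-1)\pi,\theta_0+i\pi]$, and $\mathcal V=0$ outside these intervals. Then*

$$\frac{v(\theta,t)}{\mathcal R(t)}\longrightarrow\mathcal V(\theta)\qquad\text{uniformly on }\mathbb S\text{ as }t\to T.\tag{1.3}$$

*Moreover, for $0\le j\le n$, the arc $|\theta-\theta_0-j\pi|<\pi/2$ of $(X-x_I)/\sqrt{T-t}$ converges in $C^1_{\rm loc}$, as a graph, to the line $\mathbb R\,\mathbf t(\theta_0)$.*

For a single loop ($n=1$), the constant is $d_1=\max\{\varphi(\theta_0),\varphi(\theta_0+\pi)\}$. It depends on the anisotropy along the two sides of the cusp, and not on its value at the tip.

**Corollary 2.**

*(i) Under curve shortening flow, a locally convex closed curve has a Type I singularity if and only if it shrinks to a point. Otherwise $\kappa_{\max}/\mathcal R\to1$.*

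*(ii) Theorem 1(b) applies to every locally convex finite-time singularity of the anisotropic area-preserving flow with $\inf L>0$, in particular whenever $A\ne0$. In the isotropic case, $\kappa_{\max}/\mathcal R\to1$.*

*(iii) In Theorem 1(b), let $\theta_i=\theta_0+(i-\frac12)\pi$. As $t\to T$, the $i$-th tip converges to a translator:*

$$v(\theta_i,t)\big(X(\theta_i+\vartheta,t)-X(\theta_i,t)\big)\to\int_0^\vartheta\frac{\varphi(\theta_i+s)}{\cos s}\,\mathbf t(\theta_i+s)\,ds\quad\text{in }C^1_{\rm loc}(-\tfrac\pi2,\tfrac\pi2).$$

Parts (i) and (ii) are special cases of Theorem 1. Part (iii) follows from (1.3) by integrating $X_\theta=\varphi\mathbf t/v$.

The next theorem needs no convexity. Its constant is optimal by Corollary 2.

**Theorem 3.** *Let any smooth closed immersed plane curve evolve by curve shortening flow up to its maximal time $T$. Either it becomes locally convex and shrinks to a point with a Type I singularity, or*

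$$\limsup_{t\to T}\ \frac{\max|\kappa(\cdot,t)|}{\mathcal R(t)}\ge1 .$$

We do not treat exponents $\alpha<1$, or area-preserving flows with $L\to0$. Theorem 1 covers chains with $n\ge2$, but we do not construct examples of them.

### Method

Near a singular point, the parabolically rescaled curve consists of $n+1$ almost flat *sheets*, which bound $n$ thin *fingers*. We show that the opening angle of a finger determines its length. Angle passes between neighbouring fingers at a rate that is Gaussian in their lengths. The resulting system behaves like a row of tanks draining over walls, and $1/d_i$ is the level of water trapped in tank $i$ by walls of heights $1/D_j$.

Several ingredients adapt known ideas. The slowly varying opening angle is the mechanism found in [AV]. Lemma 2.1 is a Harnack argument in the style of [Ha] and [YW]. Section 3 uses Firey's entropy [Fi], Lemma 6.1 is an alternative of Merle–Zaag type [MZ], and Section 9 uses an angle-weighted monotonicity formula as in [Ne]. Decompositions into sheets and fingers appear in other settings in [CSSZ, Su]. I know the recent preprint [NH] only by its title, and nothing below depends on it.

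## 2. Almost monotonicity of the curvature

We lift functions of $\theta$ to $\mathbb R$. Let $\rho=1/\kappa=\varphi/v$, and let $h=-X\cdot\mathbf n$ be the support function. The standard equations are

$$\begin{gathered}X=-h\mathbf n+h_\theta\mathbf t,\qquad X_\theta=\rho\mathbf t,\qquad h_{\theta\theta}+h=\rho,\\ h_t=\lambda-v,\qquad v_t=\frac{v^2}{\varphi}(v_{\theta\theta}+v-\lambda),\end{gathered}\tag{2.1}$$

$$\frac{dL}{dt}=2m\pi\lambda-\int_{\mathbb S}v\,d\theta .\tag{2.2}$$

By (2.2), $L_T$ exists and $\int_0^T\!\int_{\mathbb S}v<\infty$.

Put $r=\sqrt{T-t}$ and $\tau=-\log(T-t)$, so that $r=e^{-\tau/2}$. A dot denotes $d/d\tau$. The positive constants $c,C$ are independent of time and may change from line to line. Estimates are asserted for sufficiently large $\tau$.

**Lemma 2.1.** *Let $M(t)=1+\max_{\mathbb S\times[0,t]}v$. Then $\partial_t\log v\ge-CM$ and $\int_0^TM\,dt<\infty$.*

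*Proof.* By (2.1), $z=v_t/v$ satisfies

$$z_t=\frac{v^2}{\varphi}z_{\theta\theta}+\frac{2vv_\theta}{\varphi}z_\theta+2z^2+\frac v\varphi(\lambda z-\lambda_t).$$

Suppose $z$ has a negative minimum over $\mathbb S\times[0,t]$, attained at a positive time. At that point (H) gives $0\ge2z^2-CM(t)|z|-CM(t)^2$. Hence $z\ge-CM$. In particular,

$$v_{\theta\theta}+v\ge-\Lambda-CM/v.\tag{2.3}$$

For large $j$, let $t_j$ be the first time at which $M=2^j$. At that time $\max v=M-1$, and $v_{\theta\theta}\ge-CM$ wherever $v\ge M/4$. Thus $\int v(\cdot,t_j)\ge c2^j$. The bound on $z$ then gives

$$\int_{t_j}^{t_{j+1}}\!\!\int_{\mathbb S}v\ \ge\ c\int_{t_j}^{t_{j+1}}2^je^{-C2^j(t-t_j)}dt\ \ge\ c\min\{1,\,2^j(t_{j+1}-t_j)\}.$$

The left side is summable. Therefore $\sum2^j(t_{j+1}-t_j)<\infty$. ∎

It follows that $v\exp(-C\int_t^TM)$ is nondecreasing in $t$. Uniformly in $\theta$,

$$v\ge c,\qquad v(\theta,t)\le(1+o(1))\,v(\theta,t')\quad\text{for }t\le t'<T,\ t\to T.\tag{2.4}$$

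Also $r^2M\to0$, because $M$ is monotone and integrable.

The function $\rho$ is bounded and converges pointwise to some $\rho_T$. The function $h$ converges uniformly to some $h_T$, and it converges in $C^1$ because $h_{\theta\theta}$ is bounded. Thus $X\to X_T$ uniformly, where $X_T$ is Lipschitz, $\partial_\theta X_T=\rho_T\mathbf t$, and $L_T=\int\rho_T$.

Define

$$U=rv,\qquad H=\frac1r\int_t^Tv(\theta,t')\,dt' .$$

From (2.1), (2.3) and (2.4),

$$U\le2H,\qquad H=\frac{h-h_T}{r}+O(r),\qquad h>h_T-\Lambda r^2,\tag{2.5}$$

$$U_{\theta\theta}+U\ge-o(1)\,(1+1/U).\tag{2.6}$$

We will also use the following consequence of comparison with a cosine.

**(MP)** If $f_{\theta\theta}+f\ge0$ on an interval of length at most $1$, and $f\le b$ at its endpoints with $b\ge0$, then $f\le2b$ on the interval.

## 3. Curves that shrink to a point

*Proof of Theorem 1(a).* Translate so that $X_T=0$. Then $\dot H=H/2-U$ and $H_{\theta\theta}+H=\varphi/U+O(r)$. Let $K=\int\varphi$, and let $\bar L(\tau)$ be the supremum of the length over rescaled times $\ge\tau$.

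The signed area $A=\frac12\int h\rho$ tends to zero and satisfies $A_t=-K+\lambda L$. Hence

$$\int\varphi\frac HU=r^{-2}\Big(2A+L\int_t^T\lambda\Big)=2K+O(\bar L).$$

By Cauchy–Schwarz, $\int\varphi U/H\ge K/2-C\bar L$. Therefore

$$\frac d{d\tau}\int\varphi\log H\le C\bar L .\tag{3.1}$$

We next bound this integral from below. By (2.5), $\hat H=H+1$ satisfies $\hat H_{\theta\theta}+\hat H\ge c/H$. Thus $\hat H\ge\frac12\max\hat H$ within distance $\pi/3$ of a maximum point, and

$$\int\varphi(\log H)_+\ge c\log\max\hat H-C.$$

For the negative part, take a closed interval of length $1$ that meets $\{H<1\}$. Let $[\theta_1,\theta_2]$ be the convex hull of its intersection with $\{H\le1\}$. By (MP), $\hat H\le4$ on $[\theta_1,\theta_2]$. With $q=(\theta-\theta_1)(\theta_2-\theta)$, integration by parts gives

$$c\int_{\theta_1}^{\theta_2}\frac qH\le\int_{\theta_1}^{\theta_2}q(\hat H_{\theta\theta}+\hat H)\le C .$$

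Since $(\log H)_-\le q/H+\log(1/q)$ there, covering $\mathbb S$ by such intervals gives $\int_{\mathbb S}(\log H)_-\le C$. With (3.1), we obtain

$$\log\max\hat H(\cdot,\tau)\le C+C\int_{\tau_0}^\tau\bar L .\tag{3.2}$$

Because $\bar L\to0$, this gives $\max\hat H=e^{o(\tau)}$. Hence $L=\int h\le Cr\max\hat H\le Ce^{-\tau/4}$, so $\bar L$ is integrable. Now (3.2) bounds $H$, and (2.5) bounds $U$. ∎

## 4. Sheets and fingers

In Sections 4–8 we assume $L_T>0$. A *collapsed interval* is a maximal nondegenerate closed interval on which $X_T$ is constant. Collapsed intervals are pairwise disjoint proper subarcs of $\mathbb S$.

Fix an angle $\theta_*$, write $\theta=\theta_*+\vartheta$, and use the frame $(\mathbf t(\theta_*),\mathbf n(\theta_*))$. The arc $|\vartheta|<\pi/2$ is the graph of a convex function $f(x,t)$ with slope $p=\tan\vartheta$. The abscissa $x(\vartheta,t)$ is increasing in $\vartheta$. With

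$$a=\varphi\cos^2\vartheta,\qquad \psi(\vartheta)=\int_0^\vartheta\varphi(\theta_*+s)\,ds,$$

the flow gives, in the variables $(x,t)$,

$$f_t=af_{xx}-\lambda\sec\vartheta,\qquad \psi_t=a\psi_{xx}-\lambda\sin\vartheta\,\psi_x .\tag{4.1}$$

Suppose $\theta_*$ lies in no collapsed interval. Then $x(-1,T)<x(0,T)<x(1,T)$. So for $t$ near $T$, the graph has bounded slope over a fixed neighbourhood of $x(0,T)$. The interior Hölder estimate for the second equation in (4.1) makes $a$ Hölder continuous, and the interior $W^{2,1}_q$ estimate then bounds $\psi_x$. Hence

$$v\text{ is bounded near every angle outside the collapsed intervals.}\tag{4.2}$$

In particular, a collapsed interval exists. Fix one, and normalize it to be $I=[0,\Theta]$ with $X_T(I)=0$. For $\theta_*\in I$ we have $h_T(\theta)=\int_{\theta_*}^\theta\rho_T(s)\sin(\theta-s)\,ds$. So (2.5) gives

$$h>-\Lambda r^2\quad\text{within distance }\pi\text{ of }I.\tag{4.3}$$

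Call $\theta_*\in I$ *flat* if $x(\pm\vartheta,t)/r\to\pm\infty$ for every $\vartheta\in(0,\pi/2)$.

At a flat angle, put $u(y,\tau)=f(ry,t)/r$. Its domain exhausts $\mathbb R$, its slope $p=u_y$ tends to zero locally uniformly, and

$$u_\tau=au_{yy}-\tfrac y2u_y+\tfrac12u-r\lambda\sec\vartheta .\tag{4.4}$$

Let $\omega(\tau)=p(1,\tau)-p(-1,\tau)$ and $\bar u=\frac12\int_{-1}^1u\,dy$. By convexity, $|u(0,\tau)-\bar u|\le\omega$ and $\dot{\bar u}=\bar u/2+O(\omega+r)$. Also $r\bar u\to0$, since $X_T(\theta_*)=0$. Integrating backward from infinity gives

$$|u(0,\tau)|\le C\omega(\tau)+C\int_\tau^\infty e^{-(s-\tau)/2}\omega(s)\,ds+Cr .\tag{4.5}$$

Thus $u\to0$ in $C^1_{\rm loc}$ at every flat angle.

The next lemma says that a positive slope spreads to the left.

**Lemma 4.1.** *Let $\theta_*\in I$, $t_j\to T$, $r_j=r(t_j)$ and $s_1\in(\frac12,1]$. Put $x_j(\vartheta,s)=x(\vartheta,t_j+r_j^2s)/r_j$. Suppose that:*

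- *for each $\vartheta\in(0,\pi/2)$, $x_j(-\vartheta,s)\to-\infty$ uniformly in $s\in[0,s_1)$;*
- *$x_j(\vartheta_1,0)\le R$ for some fixed $\vartheta_1\in(0,\pi/2)$ and $R>0$.*

*Then there is $\vartheta_2\in(0,\vartheta_1)$ such that $x_j(\vartheta_2,s)\le-3$ for $\frac12\le s<s_1$ and all large $j$.*

*Proof.* In the rescaled variables, $\psi_s=a\psi_{xx}-b\psi_x$ with $b$ bounded, and $c\le a\le C$ where $|\vartheta|\le\vartheta_1$. Let $\zeta=x-R-2+(2R+10)s$. Put $B=e^{-Ns}\cos^2\zeta$ for $|\zeta|<\pi/2$, and $B=0$ otherwise. Where $B>0$,

$$e^{Ns}(B_s-aB_{xx}+bB_x)=(2a-N)\cos^2\zeta-2(2R+10+b)\cos\zeta\sin\zeta-2a\sin^2\zeta .$$

This is negative for a large $N$ independent of $j$.

Choose $\vartheta_2\in(0,\vartheta_1)$ so small that

$$\psi(\vartheta_2)<\psi(-\vartheta_2)+e^{-N}\psi(\vartheta_1).$$

Consider the region $-\vartheta_2\le\vartheta\le\vartheta_1$. In it, $B=0$ at $s=0$. For large $j$, its left boundary lies to the left of the support of $B$. On its right boundary, $\psi=\psi(\vartheta_1)$. The maximum principle therefore gives

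$$\psi\ge\psi(-\vartheta_2)+\psi(\vartheta_1)B$$

throughout the region. Hence the point $\zeta=0$ lies to the right of $x_j(\vartheta_2,s)$. For $s\ge\frac12$, this point has abscissa at most $-3$. ∎

**Proposition 4.2.** *We have $\Theta=n\pi$ for an integer $n\ge1$, and the angles $0,\pi,\dots,n\pi$ are flat.*

*Proof.* **Step 1: the endpoints are flat.** Take $\theta_*=0$. Maximality of $I$ gives $x(-\vartheta,T)<0$ for $0<\vartheta<\pi/2$. If $0$ were not flat, Lemma 4.1 would apply with $s_1=1$. Letting $s\to1$ would give $x(\vartheta_2,T)<0=x(0,T)$, contradicting monotonicity in $\vartheta$. By reflection, $\Theta$ is also flat.

**Step 2: distinct flat angles differ by at least $\pi$.** The points with $y=0$ on their two graphs are at distance $o(r)$ from the origin. The length of the arc between these points, divided by $r$, tends to infinity. This is impossible if the turning angle of the arc converges to a number smaller than $\pi$.

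**Step 3: if $\theta_*$ is flat and $\theta_*+\pi\in I$, then $\theta_*+\pi$ is flat.** Work in the frame at $\theta_*$. Consider the arc $-\pi/2\le\vartheta\le3\pi/2$ of the parallel curve $\hat X=X-\Lambda r^2\mathbf n$. It has the same tangent angles as $X$, and radius of curvature $\rho+\Lambda r^2$. Its support function $\hat h=h+\Lambda r^2$ is positive by (4.3).

Positivity of $\hat h$ means that both endpoints lie in $\{x<0\}$. It also means that the lower, convex branch crosses $\{x=0\}$ below the origin, and the upper, concave branch crosses above it. So the arc cuts off a convex region from $\{x\ge0\}$.

The area of this region tends to zero as $t\to T$. Its time derivative is at least

$$-\int_{-\pi/2}^{3\pi/2}(v+2\Lambda)(\rho+\Lambda r^2)\,d\vartheta\ge-C,$$

because $r^2M\to0$. So the area is at most $Cr^2$.

After dilation by $1/r$, the region has bounded area, and its horizontal extent tends to infinity. By convexity, its vertical width tends to zero uniformly. The lower branch tends to zero locally uniformly, since $\theta_*$ is flat and $|\hat X-X|=o(r)$. Therefore the upper branch does too. By concavity, its slope tends to zero locally uniformly on $y>0$.

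In the frame at $\theta_*+\pi$, this says that

$$x(-\vartheta,t)/r\to-\infty,\qquad\liminf_{t\to T}x(\vartheta,t)/r\ge0\qquad(0<\vartheta<\pi/2).$$

If $\theta_*+\pi$ were not flat, Lemma 4.1 with $s_1=3/4$ would contradict the second statement.

The proposition follows from these three steps by induction. ∎

For $0\le i\le n$, *sheet $i$* is the rescaled graph $u_i$ at the angle $i\pi$, in its own frame. Write $p_i=\partial_yu_i$. For $1\le i\le n$, put $Y_i=h((i-\frac12)\pi,t)/r$. Sheet $i-1$ ends at $y=Y_i$, and sheet $i$ begins at $y=-Y_i$. We have $Y_i\to\infty$ and $rY_i\to0$.

*Finger $i$* lies between these two sheets. Its width and opening angle are

$$w_i(y)=-u_{i-1}(y)-u_i(-y)\quad(0\le y\le Y_i),\qquad \varepsilon_i=w_i'(0)=p_i(0)-p_{i-1}(0).$$

The function $w_i$ is concave, and $w_i(Y_i)=0$. Let $K_i=\int_{(i-1)\pi}^{i\pi}\varphi$.

**Lemma 4.3.** *For $1\le i\le n$,*

$$\int_0^{Y_i}w_i\,dy\to K_i,\tag{4.6}$$

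$$\sup_{0\le y\le Y_i-1}\big(|p_{i-1}(y)|+|p_i(-y)|\big)\to0,\tag{4.7}$$

$$H(\theta,\tau)/Y_i\to|\sin\theta|\quad\text{locally uniformly on }((i-1)\pi,i\pi).\tag{4.8}$$

*Proof.* The signed area $r^2\int w_i$ tends to zero. Its $t$-derivative is $-\int(\varphi-\lambda\rho)\,d\theta$, taken over an interval converging to $[(i-1)\pi,i\pi]$. This derivative tends to $-K_i$, which proves (4.6).

By (4.3), $w_i(0)\ge-Cr$. Hence $w_i+Cr$ is nonnegative and concave, with bounded integral. It follows that $|w_i|\le C/Y_i$, and so $w_i'(Y_i-1)\ge-C/Y_i$. Thus

$$[p_{i-1}(Y_i-1)-p_{i-1}(0)]+[p_i(0)-p_i(1-Y_i)]=w_i'(0)-w_i'(Y_i-1)\le o(1).$$

Both brackets are nonnegative and the slopes are monotone, so (4.7) follows.

For $\theta$ in a compact subset of $((i-1)\pi,i\pi)$, (4.7) shows that $X/r$ has abscissa in $[Y_i-1,Y_i]$ in the frame of sheet $i-1$. By convexity, the ordinate is at least $-o(Y_i)$ on the lower branch and at most $o(Y_i)$ on the upper branch. The branches differ by $O(1/Y_i)$, so both ordinates are $o(Y_i)$. Since $H=-X\cdot\mathbf n/r+O(r)$ on $I$, we obtain (4.8). ∎

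## 5. Weighted identities on a sheet

Fix $\delta\in(0,1/100)$. Recall that $D_i=\varphi(i\pi)$. Choose $p_*>0$ so small that, on sheet $i$,

$$|a/D_i-1|\le\delta/2\quad\text{for }|p|\le p_* .$$

Constants, and the meaning of "large $\tau$", may now depend on $\delta$.

On a sheet, regard $y$ as a function of $(p,\tau)$, and put $Q=ap_y=U\sec\vartheta$. Differentiating (4.4) in $y$ and inverting gives

$$y_\tau=-Q_p+\tfrac y2+r\lambda\sin\vartheta,\qquad Qy_p=a .$$

For $\Xi\in C^2(\mathbb R)$, write $\langle\Xi\rangle_i=\int_{-p_*}^{p_*}\Xi(y(p,\tau))\,dp$ on sheet $i$. Integration by parts gives

$$\frac d{d\tau}\langle\Xi\rangle_i=\int_{-p_*}^{p_*}\mathcal A\Xi\,dp-\big[Q\,\Xi'(y)\big]_{-p_*}^{p_*},\qquad\mathcal A\Xi=a\Xi''+\Big(\frac y2+r\lambda\sin\vartheta\Big)\Xi' .\tag{5.1}$$

At every endpoint $p=\pm p_*$ we have

$$Q\le C|y|.\tag{5.2}$$

Indeed, at an endpoint belonging to finger $i$, (4.7) gives $Y_i-1\le|y|\le Y_i$, and $U\le2H\le CY_i$ by (4.8). There are two other endpoints: the left end of sheet $0$ and the right end of sheet $n$. There $|y|\ge c/r$ by maximality of $I$, and $U\le rM\le C/r$.

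### Decay of the central curvature

Put

$$Y=\min_{1\le i\le n}Y_i,\qquad k=r+\sum_{i=0}^n\big\langle e^{-y^2/(5D_i)}\big\rangle_i .$$

Flatness gives $k\to0$. For $\Xi=e^{-y^2/(5D_i)}$,

$$\frac{\mathcal A\Xi}{\Xi}=-\frac{2a}{5D_i}-\Big(1-\frac{4a}{5D_i}\Big)\frac{y^2}{5D_i}+O(r|y|)\le-\frac38 .$$

So (5.1) and (5.2) yield

$$\dot k\le-\tfrac38k+e^{-cY^2}.\tag{5.3}$$

### Drift of the slope

We average the slope against slightly asymmetric Gaussians. The asymmetry gives the nonlinear errors a sign. Define probability densities

$$\chi_i^+(y)=c_i\exp\Big(-\frac{y^2+\delta y|y|}{4D_i}-y\Big),\qquad\chi_i^-(y)=\chi_i^+(-y),$$

and set

$$\Xi_i^\pm(y)=\int_y^\infty\chi_i^\pm,\qquad P_i^\pm=\langle\Xi_i^\pm\rangle_i-p_*,\qquad k_i^\pm=\langle\chi_i^\pm\rangle_i .$$

We have $p_i(0)=\langle\mathbf 1_{y<0}\rangle_i-p_*$ and $|\Xi_i^\pm-\mathbf 1_{y<0}|\le C\chi_i^\pm$. Hence

$$|P_i^\pm-p_i(0)|+\big(p_i(1)-p_i(-1)\big)\le Ck_i^\pm\le Ck .\tag{5.4}$$

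By the choice of $p_*$,

$$\mathcal A\Xi_i^+=\chi_i^+\Big(\frac{a(y+\delta|y|)}{2D_i}-\frac y2+a-r\lambda\sin\vartheta\Big)\ge c\chi_i^+ .$$

Similarly, $\mathcal A\Xi_i^-\le-c\chi_i^-$. Also $|\mathcal A\Xi_i^\pm|\le Ce^{-y^2/(5D_i)}$, so

$$|\dot P_i^\pm|\le Ck+e^{-cY^2}.\tag{5.5}$$

Now put

$$\xi_i=4/Y_i^2\quad(1\le i\le n),\qquad\xi_0=\xi_{n+1}=0,$$

with the convention $e^{-1/0}=0$. In (5.1), discard the boundary term with the favourable sign and estimate the other by (5.2). This gives

$$\dot P_i^+\ge ck_i^+-e^{-\frac{1-2\delta}{D_i\xi_i}}-r,\qquad-\dot P_i^-\ge ck_i^--e^{-\frac{1-2\delta}{D_i\xi_{i+1}}}-r .\tag{5.6}$$

If $i<n$, then $y\in[Y_{i+1}-1,Y_{i+1}]$ for $p\in[p_*/2,p_*]$ on sheet $i$. The corresponding statement holds on the left if $i>0$. Hence, for any fixed $c>0$ and large $\tau$,

$$ck_i^+\ge e^{-\frac{1+2\delta}{D_i\xi_{i+1}}},\qquad ck_i^-\ge e^{-\frac{1+2\delta}{D_i\xi_i}} .\tag{5.7}$$

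## 6. The opening angle determines the length

Define

$$E(\tau)=\sup_{s\ge\tau}\max_i|\varepsilon_i(s)|,\qquad k^*(\tau)=\sup_{s\ge\tau}k(s).$$

Both decrease to zero. By (4.5) and (5.4), $|w_i(0)|\le Ck^*$. Concavity and (4.6) give

$$K_i+o(1)\le w_i(0)Y_i+\tfrac12\varepsilon_iY_i^2 .\tag{6.1}$$

**Lemma 6.1.** *For large $\tau$,*

$$k^*\le e^{-c/E},\qquad Y^2\ge c/E,\qquad E\ge c/\log\tau .$$

*Moreover, $1/E(\tau+1)-1/E(\tau)\to0$.*

*Proof.* Put $\Omega=E+k^*$. By (6.1), $Y^2\ge c/\Omega$.

Since $v\ge c$, we have $w_i''\le-cr$. Therefore

$$0=w_i(Y_i)\le w_i(0)+\varepsilon_iY_i-crY_i^2,$$

so $rY_i\le C\Omega$. Combining the two bounds on $Y_i$ gives

$$\Omega\ge ce^{-\tau/3}.\tag{6.2}$$

Integrate (5.3) and (5.5) over unit intervals, use (5.4), and take suprema. For a fixed $c_1>0$,

$$\begin{aligned}k^*(\tau+1)&\le e^{-3/8}k^*(\tau)+e^{-c_1/\Omega(\tau)},\\ 0\le E(\tau)-E(\tau+1)&\le Ck^*(\tau)+e^{-c_1/\Omega(\tau)}.\end{aligned}\tag{6.3}$$

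Restrict for now to integer $\tau$, and fix a small $\eta>0$. Suppose $k^*\ge\eta E$ at all large integers. Then $k^*(\tau+1)\le(e^{-3/8}+o(1))k^*(\tau)$, and so $\Omega=o(e^{-\tau/3})$. This contradicts (6.2).

Hence $k^*\le\eta E$ at arbitrarily large integers. At such an integer,

$$k^*(\tau+1)\le(e^{-3/8}\eta+o(1))E(\tau),\qquad E(\tau+1)\ge(1-C\eta-o(1))E(\tau).$$

So the inequality $k^*\le\eta E$ persists. Since $\eta$ is arbitrary, $k^*=o(E)$ and $E(\tau+1)/E(\tau)\to1$.

By (6.3), $q=k^*/E^3$ now satisfies $q(\tau+1)\le\frac34q(\tau)+o(1)$, so it is bounded. The second line of (6.3) then gives $1/E(\tau+1)-1/E(\tau)\to0$.

It follows that $q=k^*e^{c_1/(2E)}$ satisfies the same recursion, and is also bounded. Thus $k^*$ and $E(\tau)-E(\tau+1)$ are both $O(e^{-c_1/(2E)})$. Therefore $e^{c_1/(4E)}$ has bounded increments, which gives $E\ge c/\log\tau$.

Monotonicity of $E$ and $k^*$ extends these conclusions to all large $\tau$. ∎

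**Proposition 6.2.** *With $\mu_i=K_i/2$, we have $\varepsilon_i=\mu_i\xi_i+o(E)$ for $1\le i\le n$.*

*Proof.* By (6.1) and Lemma 6.1,

$$\varepsilon_i\ge2K_i/Y_i^2-o(E)=\mu_i\xi_i-o(E).\tag{6.4}$$

For the converse, fix $\eta\in(0,1/4)$. It suffices to show that $\varepsilon_i\le\mu_i\xi_i+5\eta E$ for large $\tau$. We may assume $\varepsilon_i(\tau)\ge\eta E(\tau)$. Write $E=E(\tau)$, and put

$$R=\big(2K_i/\varepsilon_i(\tau)\big)^{1/2},\qquad J=[\tau-1/E,\ \tau].$$

Then $R$ is comparable to $E^{-1/2}$.

By Lemma 6.1, $J\subset[\tau/2,\tau]$ and $E(s)=(1+o(1))E$ on $J$. By (5.4) and (5.5), $\varepsilon_i$ varies on $J$ by at most $CE^{-1}e^{-c/E}=o(E)$. So (6.4) gives

$$Y_i(s)\ge(1-\eta)R+1\qquad(s\in J).$$

Choose a smooth $\Xi\ge0$ with $\Xi=e^{-y}$ for $y\ge0$ and $\Xi=0$ for $y\le-1$. On sheet $i-1$ we have $\mathcal A\Xi\le-\Xi+Ce^{-y^2/(5D_{i-1})}$. By (5.1) and (5.2), $N=\langle\Xi\rangle_{i-1}$ satisfies

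$$\dot N\le-N+Ck+CRe^{-(1-\eta)R}\quad\text{on }J .$$

Since $N$ is bounded, $N(\tau)\le Ce^{-c/E}+CRe^{-(1-\eta)R}$.

Put $R_1=(1-2\eta)R$. At time $\tau$, the slopes over $[0,R_1]$ lie in $[-p_*,p_*]$ by (4.7). Therefore

$$0\le p_{i-1}(R_1)-p_{i-1}(0)\le e^{R_1}N(\tau)\le Ce^{R-c/E}+CRe^{-\eta R}=o(E).$$

The reflected argument gives $p_i(0)-p_i(-R_1)=o(E)$. Hence $w_i(R_1)=(1+o(1))\varepsilon_iR_1$.

By concavity and (4.6),

$$K_i+o(1)\ge\tfrac12Y_iw_i(R_1)+\tfrac12R_1w_i(0).$$

The last term is $o(1)$, so $Y_i\le(1+o(1))R/(1-2\eta)$. Equivalently, $\mu_i\xi_i\ge((1-2\eta)^2-o(1))\varepsilon_i$. Since $\varepsilon_i\le E$, the required bound follows. ∎

## 7. Dynamics of a chain of fingers

**Proposition 7.1.** *For $1\le i\le n$, we have $\xi_i\log\tau\to1/d_i$.*

Think of finger $i$ as a tank with level $\xi_i$ and cross-section $\mu_i$. Sheet $j$ is the wall between tanks $j$ and $j+1$.

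A *block* is a set $B=(j,l]=\{j+1,\dots,l\}$ with $0\le j<l\le n$. Its *walls* are $j$ and $l$. At either wall, $\xi^{\rm in}$ and $\xi^{\rm out}$ denote the adjacent levels inside and outside $B$. Put

$$\mu_B=\sum_{i\in B}\mu_i,\qquad S_B^-=P_l^--P_j^+,\qquad S_B^+=P_l^+-P_j^- .$$

By (5.4), Lemma 6.1 and Proposition 6.2,

$$S_B^\pm=\sum_{i\in B}\mu_i\xi_i+o(E).\tag{7.1}$$

For a wall $e$, define

$$F_e(\xi,\xi')=\exp\Big(-\frac{1+2\delta}{D_e\xi}\Big)-\exp\Big(-\frac{1-2\delta}{D_e\xi'}\Big).$$

Summing (5.6) and (5.7) over the two walls of $B$ gives

$$\dot S_B^-\le-\sum_eF_e(\xi^{\rm in},\xi^{\rm out})+2r,\qquad\dot S_B^+\ge\sum_eF_e(\xi^{\rm out},\xi^{\rm in})-2r .\tag{7.2}$$

These inequalities determine the direction of flow only when adjacent levels differ by a definite factor. We therefore select blocks that have such a gap at their walls.

Let $c_0=\min\mu_i$. Take $\nu>0$ small, and from now on let $\delta=c_0\nu/10$. Given a block $B_0$, define

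$$G=\max_{B\subset B_0}\frac{S_B^-}{\mu_B-\nu\mu_B^2},\qquad g=\min_{B\subset B_0}\frac{S_B^+}{\mu_B+\nu\mu_B^2},$$

where $B$ ranges over blocks. These functions are locally Lipschitz. At almost every time, each has the same derivative as a quotient that attains it. By (7.1),

$$\begin{gathered}\max_{B_0}\xi_i-o(E)\le G\le2\max_{B_0}\xi_i+o(E),\\ \tfrac12\min_{B_0}\xi_i-o(E)\le g\le\min_{B_0}\xi_i+o(E).\end{gathered}\tag{7.3}$$

**Lemma 7.2.** *There is $C_0$, depending only on the $\mu_i$, such that the following hold for any fixed $c>0$ and large $\tau$.*

*(i) Suppose $G\ge cE$ and $B$ attains $G$. Let $e$ be a wall of $B$ that either is not a wall of $B_0$ or belongs to $\{0,n\}$. Then*

$$F_e(\xi^{\rm in},\xi^{\rm out})\ge\exp\Big(-\frac{1+C_0\nu}{D_eG}\Big).$$

*(ii) Suppose $g\ge cE$ and $B$ attains $g$. Then $\xi^{\rm in}\le(1+C_0\nu)g$ at both walls of $B$. If a wall $e$ of $B$ is not a wall of $B_0$, then $F_e(\xi^{\rm out},\xi^{\rm in})\ge0$.*

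*Proof.* (i) Compare $B$ with the block, possibly empty, obtained by removing the tank just inside $e$. By (7.1),

$$\xi^{\rm in}\ge G(1-2\nu\mu_B+c_0\nu)-o(E).$$

If $e$ is not a wall of $B_0$, we may instead add the tank just outside $e$. This gives

$$\xi^{\rm out}\le G(1-2\nu\mu_B-c_0\nu)+o(E).$$

If $e\in\{0,n\}$, then $\xi^{\rm out}=0$. In both cases, $\xi^{\rm in}\ge(1+c_0\nu)\xi^{\rm out}$.

Since $(1-2\delta)(1+c_0\nu)>1+2\delta$ and $\xi^{\rm in}\to0$, the second exponential in $F_e$ is eventually at most half the first. The lower bound on $\xi^{\rm in}$ now proves (i).

(ii) The same comparisons give

$$\xi^{\rm in}\le g(1+2\nu\mu_B-c_0\nu)+o(E)$$

and, if $e$ is not a wall of $B_0$,

$$\xi^{\rm out}\ge g(1+2\nu\mu_B+c_0\nu)-o(E).$$

In the latter case $\xi^{\rm out}\ge(1+c_0\nu)\xi^{\rm in}$, which gives the sign of $F_e$. ∎

We also use an elementary fact.

**(T)** Suppose $f$ is locally Lipschitz on $[\tau_0,\infty)$, $f(\tau_0)>0$, and $b(\tau)$ decreases to zero. If $\dot f\ge0$ almost everywhere on $\{f\le b\}$, then $f\ge\min\{f(\tau_0),b\}$. In particular, $f\ge b$ eventually.

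*Proof of Proposition 7.1.* Put $Z_i=\xi_i\log\tau$. Note that $E$ and $Z_i$ do not depend on $\nu$.

**Step 1: $E\le C/\log\tau$.** Take $B_0=(0,n]$, and let $G^*(\tau)=\sup_{s\ge\tau}G(s)$. By (7.3) and Proposition 6.2, $G^*$ is comparable to $E$.

Whenever $G\ge G^*/2$, Lemma 7.2(i) applies to both walls of a maximizing block. Also $G\ge c/\log\tau$ at such times, so the term $2r$ in (7.2) is negligible. Hence

$$\dot G\le-e^{-C/G}\quad\text{a.e. on }\{G\ge G^*/2\}.\tag{7.4}$$

If $G(\tau)<G^*(\tau)$ at a large time $\tau$, the supremum is attained at a later time. By (7.4), $G$ is strictly decreasing in a neighbourhood of that time, which is impossible. Thus $G=G^*$ eventually, and (7.4) gives $\frac d{d\tau}e^{C/G}\ge1$. This proves the claim.

From now on, $E$ is comparable to $1/\log\tau$, and all the $Z_i$ are bounded.

**Step 2: $\limsup Z_i\le1/d_i$.** By (1.2),

$$1/d_i=\min\Big\{\max_{j<i}1/D_j,\ \max_{j\ge i}1/D_j\Big\}.$$

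Suppose the claim fails. Among the indices for which it fails, choose $i$ with the largest value of $Z:=\limsup Z_i$. By reflection, we may assume $1/D_j<Z$ for all $j<i$.

Let $l\ge i$ be the first wall with $1/D_l\ge Z$, or let $l=n$ if there is none. If $l<n$, then $1/d_{l+1}\le1/D_l$. So the choice of $Z$ gives $\limsup Z_{l+1}\le1/D_l$, and therefore

$$F_l(\xi_l,\xi_{l+1})\ge-\tau^{-1+3\delta}.\tag{7.5}$$

Choose $Z'\in(0,Z)$ and $\gamma>0$ such that $1/(D_jZ')\le1-2\gamma$ for all $j<l$. Take $B_0=(0,l]$, and take $\nu$ small compared with $\gamma$.

Suppose $G\ge Z'/\log\tau$. By Lemma 7.2(i), the left wall of a maximizing block has $F_e\ge\tau^{-1+\gamma}$. By that lemma or by (7.5), its right wall has $F_e\ge-\tau^{-1+3\delta}$. So (7.2) gives

$$\frac d{d\tau}\Big(G-\frac{Z'}{\log\tau}\Big)\le-c\tau^{-1+\gamma}\quad\text{a.e. where }G\ge\frac{Z'}{\log\tau}.$$

The right side is not integrable. Hence $G\le Z'/\log\tau$ eventually. By (7.3), $Z\le Z'$, a contradiction.

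**Step 3: $\liminf Z_i>0$.** For the single tank $i$, put $S=P_i^+-P_{i-1}^-$ and $\hat k=k_i^++k_{i-1}^-$. By (7.1) and (5.6),

$$S=\mu_i\xi_i+o(1/\log\tau),\qquad\dot S\ge c\hat k-2e^{-c/\xi_i}-2r .\tag{7.6}$$

So there is $c_2>0$ such that $\dot S\ge-\tau^{-2}$ whenever $S\le2c_2/\log\tau$.

If $S>1/\tau$ at arbitrarily large times, apply (T) with $f=S-1/\tau$ and $b=c_2/\log\tau$. This gives $\liminf Z_i>0$, and we call the tank *full*. Otherwise $Z_i\to0$, and we call it *empty*.

Since $E\ge c/\log\tau$, Proposition 6.2 shows that some tank is full. If some tank is empty, choose an empty tank $i$ adjacent to a full one. Then (5.7) gives $\hat k\ge\tau^{-C}$, while both negative terms in (7.6) decay faster than every power of $\tau$. Hence $\dot S\ge c\hat k$. Since $S\to0$,

$$S<0,\qquad|S(\tau)|\ge c\int_\tau^\infty\hat k\ge c\tau^{-C}.\tag{7.7}$$

By (4.5), (5.4) and (7.7), $|w_i(0)|\le C(\hat k+|S|)$. Concavity gives $w_i(0)+\varepsilon_iY_i\ge0$. Using (5.4) again,

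$$-\frac C{Y_i}(\hat k+|S|)\le\varepsilon_i\le S+C\hat k .$$

As $Y_i\to\infty$, this implies $|S|\le C\hat k\le C\dot S$. Thus $|S|$ decays exponentially, contradicting (7.7). So every tank is full.

**Step 4: $\liminf Z_i\ge1/d_i$.** By (1.2), there is a block $B_0\ni i$ whose two walls satisfy $D_e\le d_i$. By Step 3 and (7.3), $g\ge c/\log\tau$.

Fix $Z'\in(0,1/d_i)$. For small $\nu$, there is $\gamma>0$ with

$$\frac{1-2\delta}{(1+C_0\nu)d_iZ'}\ge1+\gamma .$$

Suppose $g\le Z'/\log\tau$, and apply Lemma 7.2(ii) to a minimizing block. A wall shared with $B_0$ has $F_e(\xi^{\rm out},\xi^{\rm in})\ge-\tau^{-1-\gamma}$. Any other wall has $F_e\ge0$. So $\dot g\ge-C\tau^{-1-\gamma}$.

For a suitable $C_1$, apply (T) with

$$f=g-C_1\tau^{-\gamma},\qquad b=Z'/\log\tau-C_1\tau^{-\gamma}.$$

It gives $\liminf g\log\tau\ge Z'$. By (7.3), $\liminf Z_i\ge Z'$. Let $Z'\uparrow1/d_i$. ∎

## 8. Proof of Theorem 1(b)

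By Proposition 4.2, each collapsed interval has length a positive multiple of $\pi$, so there are finitely many. Convergence of the sheets to a line was proved after (4.5).

Proposition 7.1 says that $Y_i\sim2\sqrt{d_i\log\tau}$. Put $W=\int_t^Tv\,dt'=rH$. By (4.8),

$$W(\theta,t)=(2+o(1))\,\mathcal V(\theta)\,r\sqrt{\log\tau}\tag{8.1}$$

locally uniformly on each interval $((i-1)\pi,i\pi)$.

For fixed $\eta\in(0,1)$, (2.4) gives

$$(1-o(1))\frac{W(t-\eta r^2)-W(t)}{\eta r^2}\le v(t)\le(1+o(1))\frac{W(t)-W(t+\eta r^2)}{\eta r^2}.$$

Insert (8.1), let $t\to T$, and then let $\eta\to0$. We find that

$$V:=v/\mathcal R=U/\sqrt{\log\tau}\ \longrightarrow\ \mathcal V$$

locally uniformly on these open intervals. By (4.2), the same holds locally uniformly outside the collapsed intervals.

It remains to consider the finitely many flat angles $\theta_*$, at which $\mathcal V$ vanishes. Fix a small $\eta>0$. For large $\tau$ we have $V(\theta_*\pm\eta)\le C_2\eta$, with $C_2$ independent of $\eta$.

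On any component of $\{V>C_2\eta\}$ in $(\theta_*-\eta,\theta_*+\eta)$, (2.6) gives $(V+\eta)_{\theta\theta}+(V+\eta)\ge0$ for large $\tau$. By (MP), $V\le2(C_2+1)\eta$ on $[\theta_*-\eta,\theta_*+\eta]$. This proves the uniform convergence (1.3).

Finally, (1.3) and (4.2) show that the set of angles near which $\kappa$ is unbounded is exactly the union of the collapsed intervals. ∎

## 9. Curves with inflection points

*Proof of Theorem 3.* Let $\Gamma(z,t)$, $z\in\mathbb R/\mathbb Z$, solve $\Gamma_t=\Gamma_{ss}$, and let $m\in\mathbb Z$ be its rotation index. The tangent angle, lifted to $z\in\mathbb R$, satisfies $\theta_t=\theta_{ss}$ and $\theta_s=\kappa$.

By the Sturmian theorem [An1], the number of zeros of $\kappa$ is finite and nonincreasing for $t>0$, and it drops at every multiple zero. So after some time $t_0$, this number is constant and all zeros are simple. If there are none, Theorem 1 applies after a choice of orientation, and we are done.

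Otherwise, follow one zero $z_0(t)$ and put $\theta_0(t)=\theta(z_0(t),t)$. Then $d\theta_0/dt=\kappa_s(z_0(t),t)$. Since $(\kappa\,ds)_t=\kappa_{ss}\,ds$,

$$\frac d{dt}\int|\kappa|\,ds=-2\sum_{\kappa=0}|\kappa_s| .$$

Thus the total absolute curvature is bounded, and $\int_{t_0}^T|d\theta_0/dt|\,dt<\infty$.

**An integral bound.** On $[z_0(t),z_0(t)+1]$, define

$$f=(\theta-\theta_0)(\theta-\theta_0-2\pi m).$$

This function is bounded, and both $f$ and $f_s$ vanish at the two endpoints. Moreover,

$$f_t-f_{ss}=-2\kappa^2+O(|d\theta_0/dt|).$$

For any $x_0\in\mathbb R^2$, let $\Phi=(4\pi r^2)^{-1/2}e^{-|\Gamma-x_0|^2/(4r^2)}$. The weighted form of Huisken's monotonicity formula [Hu] has no boundary terms here, and reads

$$\frac d{dt}\int f\Phi\,ds=\int(f_t-f_{ss})\Phi\,ds-\int f\Big(\kappa+\frac{(\Gamma-x_0)\cdot\mathbf n}{2r^2}\Big)^2\Phi\,ds .$$

The same formula with $f=1$ shows that $\int\Phi\,ds$ is bounded and that the last term is integrable in time. Consequently,

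$$\int_{t_0}^T\!\!\int\kappa^2\Phi\,ds\,dt<\infty .\tag{9.1}$$

Suppose now, for contradiction, that $|\kappa|\le\beta\mathcal R$ near $T$, with $\beta<1$. Then $\Gamma$ converges uniformly to a map $\Gamma_T$, and

$$|\Gamma(z,t')-\Gamma(z,t)|\le(2\beta+o(1))\,r\sqrt{\log\tau}\qquad(t\le t'\le T).\tag{9.2}$$

Choose $z_*$ such that $\kappa$ is unbounded in every neighbourhood of $(z_*,T)$. Translate so that $\Gamma_T(z_*)=0$, and take $x_0=0$. Fix $\beta_1\in(\beta,1)$ and put $\varrho=2\beta_1r\sqrt{\log\tau}$. Let $J_t$ be the component of $\{z:|\Gamma(z,t)|<\varrho\}$ containing $z_*$.

**Claim: $\int_{J_t}|\kappa|\,ds\ge1$ for all $t$ near $T$.** If $L\to0$, then $J_t$ is the whole curve by (9.2), and the claim holds.

Suppose instead that $L\ge c$. The mean $\bar\theta=L^{-1}\int_{0\le z\le1}\theta\,ds$ satisfies

$$|\bar\theta_t|=L^{-1}\Big|\int(\theta-\bar\theta)\kappa^2ds\Big|\le C|L_t| .$$

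So $\theta$ is bounded on bounded $z$-intervals, uniformly up to time $T$.

Suppose the claim fails at a late time $t$. Then $J_t$ is a proper arc, and on it $|\theta-\theta_*|\le1$ at time $t$, where $\theta_*=\theta(z_*,t)$. By (9.2), the images of its endpoints stay at distance at least $Rr$ from the origin until time $T$. Here $r=r(t)$ and $R=(\beta_1-\beta)\sqrt{\log\tau}$.

Both $\theta$ and $|\Gamma|^2+2t'$ solve the heat equation along the flow. The maximum principle on $J_t\times[t,T)$ gives

$$|\theta(z,t')-\theta_*|\le1+C\,\frac{|\Gamma(z,t')|^2+2(t'-t)}{R^2r^2}.$$

For large $R$, the flow of this arc is therefore proper in the ball of radius $2r$, and $|\theta-\theta_*|\le1.1<\pi/2$ there. Under such a gradient bound, the Ecker–Huisken interior estimate [EH, Theorem 3.1] gives $\kappa^2\le C(r^{-2}+(t'-t)^{-1})$ in the ball of radius $r$. This contradicts the choice of $z_*$ and proves the claim.

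**Conclusion.** Choose a subarc of $J_t$ with total absolute curvature $1$. Its tangent angle varies by at most $1$, so its length is at most $C\varrho$. By Cauchy–Schwarz,

$$r^2\int\kappa^2\Phi\,ds\ge\frac{cr}{\varrho}\,e^{-\varrho^2/(4r^2)}\ge\frac{c\,\tau^{-\beta_1^2}}{\sqrt{\log\tau}} .$$

Since $dt=r^2d\tau$ and $\beta_1<1$, this contradicts (9.1). ∎
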